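\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Fbar}{{\overline{\F}}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\mubar}{{\overline{\mu}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
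\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Gonality of Galois covers in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H51; Secondary 11G20, 14H30, 14F20}
\keywords{gonality, Galois cover, abstract modular curve, image of Galois}

\begin{abstract}
Fix a smooth projective curve $Y$ over a finite field.
We prove that a geometrically connected \'etale Galois cover of $Y$
of degree $D$ has geometric gonality $D^{1-o(1)}$, whatever its Galois group.
The same holds with arbitrary ramification away from one rational point,
provided that the chief factors of the group have order $D^{o(1)}$.
It follows that in characteristic $p$ the level covers attached to any
smooth proper family over a curve have almost linear gonality:
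at all levels if the base is complete,
and at levels without large prime factors in general.
This yields open image theorems over function fields
in which the index is bounded in terms of the gonality,
with the optimal exponent.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gonality}

Our curves are smooth and geometrically connected,
and they are projective unless they are called $U$.
We write $\gamma(X)$ for the \defi{geometric gonality} of a curve $X$,
the least degree of a nonconstant rational function on $X$
over an algebraic closure of the ground field.
It does not increase under good reduction,
and a nonconstant morphism $\pi\colon X \to Y$ gives
\begin{equation}
\label{E:facts}
  \gamma(Y) \le \gamma(X) \le (\deg \pi)\, \gamma(Y);
\end{equation}
see \cite[Proposition~A.1]{Poonen}.
So the gonality of the covers of a fixed curve grows at most linearly
in the degree.

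\subsection{Modular curves}

Abramovich \cite{Abramovich} showed that complex modular curves
attain this linear growth.
Poonen \cite{Poonen} suggested that they do so in characteristic $p$ as well.
He proved that their gonality tends to infinity,
and that for level prime to $p$ it grows at least like the square root
of the index.

The question makes sense for the ``abstract modular curves''
obtained by adding level structure to any family of varieties over a curve.
Over the complex numbers, Ellenberg, Hall and Kowalski \cite{EHK}
treated large classes of these by combining the Li--Yau inequality
with expansion in finite linear groups.
Ellenberg \cite[\S3]{Ellenberg} asked whether such results
hold in characteristic $p$, where that method is not available.
Cadoret and Tamagawa developed algebraic methods showing that gonality
tends to infinity in various cases \cite{CT13,CT16}; see also \cite{Ambrosi}.
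As far as we know, the published lower bounds for the geometric gonality
of tame covers in this setting rest on the Castelnuovo--Severi inequality,
and none exceeds the square root of the degree in order of magnitude.

We obtain the exponent $1$.
It turns out that no modular interpretation is needed.
A \defi{geometric Galois cover} over $\F_q$ is a morphism $X \to Y=X/G$
of curves over $\F_q$, where $G$ is a subgroup of $\Aut_{\F_q}(X)$.
The following are our two main theorems.

\begin{theorem}
\label{T:etale}
Fix a curve $Y$ over $\F_q$ and $\eps>0$.
There exists $c>0$ such that every \'etale geometric Galois cover $X \to Y$,
with group $G$, satisfies
\[
  \gamma(X) \ge c\, |G|^{1-\eps}.
\]
\end{theorem}

For a finite group $G$, let $\Lambda(G)$ be the largest order
of a chief factor of $G$, with $\Lambda(1)=1$.
For instance, $\Lambda(G)=\ell$ if $G$ is a nontrivial $\ell$-group.

\begin{theorem}
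\label{T:chief}
Fix $q$ and $\eps>0$.
There exists $C$ such that every geometric Galois cover $X \to Y$ over $\F_q$,
with group $G$, that is unramified above at least one point of $Y(\F_q)$
satisfies
\[
  \gamma(X) \ge |G|^{1-\eps} \Lambda(G)^{-C}.
\]
\end{theorem}

In Theorem~\ref{T:chief} the curve $Y$ may vary,
and the ramification may be wild.
The ratio $(\deg f)/|G|$ is the height of a function $f$ on $X$
relative to $\F_q(Y)$.
So these theorems are analogues of the lower bound of Amoroso and Masser
\cite{AM} for the height of a generator of a Galois number field.

\begin{remark}
The automorphisms must be defined over $\F_q$.
Let $Y$ have genus $g \ge 2$, embed it in its Jacobian,
and let $X$ be its inverse image under multiplication by $m$, with $p \nmid m$.
Then $X \to Y$ is \'etale of degree $m^{2g}$ and is Galois over $\Fbar_q$,
but restricting $|3\Theta|$ to $X$ gives $\gamma(X) \le 3g\, m^{2g-2}$.
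\end{remark}

\subsection{Outline of the proofs}

The starting point of \cite{Poonen} is Ogg's observation \cite{Ogg}
that many rational points force large gonality.
Our curves need not have many rational points.
We show instead that a function of degree $|G|^{1-\eps}$
is incompatible with even a large \emph{constant} number
of suitably separated points on a twist of $X$ or of a quotient of $X$.

Section~\ref{S:small} sets up the notation.
For Theorem~\ref{T:etale}, Section~\ref{S:envelope} shows that
the relations of low degree among the conjugates of such a function
define a variety $V$ of bounded dimension, with an equivariant map $X \to V$.
The cotangent bundle of $V$, restricted to $X$, descends to $Y$,
where its slopes are too small to be nonzero.
Section~\ref{S:etale} then plays the diagonal of $V \times V$
against the graph of Frobenius.
Section~\ref{S:chief} proves Theorem~\ref{T:chief} by a similar count,
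in which the graphs of many random automorphisms replace
the thickened diagonal.
Sections \ref{S:group} and~\ref{S:Galois} contain the applications.

Several tools are borrowed.
The choice of a scale with bounded doubling is as in \cite{Gromov}.
Differentiating equations until their zero locus stabilizes
is the method of zero estimates and of the product theorem \cite{Faltings};
to make it work in characteristic $p$ we add the Frobenius roots of \cite{BMS}.
The construction of $V$ imitates Weil's regularization \cite{Weil},
and the use of auxiliary functions along the graph of Frobenius
comes from the method of Stepanov and Bombieri \cite{Bombieri}.

\subsection{Application to the image of Galois}

Let $U$ be a curve over an algebraically closed field $k$
of characteristic $p$, let $\calX \to U$ be smooth and proper,
and let $u \in U(k)$.
Let $\Pi$ be the image of
\[
  \pi_1(U,u) \to \prod_{\ell \ne p} \GL\bigl(H^*(\calX_u,\Q_\ell)\bigr),
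\]
and let $\Pi_\ell$ be its projection to the factor indexed by $\ell$.
An open subgroup $H \le \Pi$ defines a cover of $U$,
whose smooth projective model is the \defi{abstract modular curve} $X_H$.
Let $L(H)$ be the least $L \ge 1$ such that $H$ contains the kernel
of the projection $\Pi \to \prod_{\ell \le L} \Pi_\ell$.
This is the largest prime dividing the level of $H$.

\begin{theorem}
\label{T:modular}
Fix $\calX \to U$ and $\eps>0$.
There exist $c>0$ and $C \ge 0$ such that for every open subgroup $H \le \Pi$,
\[
  \gamma(X_H) \ge c\, (\Pi:H)^{1-\eps} L(H)^{-C}.
\]
If $U$ is projective, one can take $C=0$.
\end{theorem}

\begin{corollary}
\label{C:image}
Fix $\calX \to U$ and $\eps>0$.
Let $Z \dashrightarrow U$ be any nonconstant rational map from a curve over $k$.
For each fixed $\ell \ne p$, the image of the absolute Galois group of $k(Z)$
has index $O(\gamma(Z)^{1+\eps})$ in $\Pi_\ell$.
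If $U$ is projective, its image has index $O(\gamma(Z)^{1+\eps})$ in $\Pi$.
\end{corollary}

When the monodromy group is infinite, taking $Z=X_H$ shows that
no exponent below $1$ is possible.
The next theorem allows $\ell=p$,
so it covers generalizations of the Igusa tower.

\begin{theorem}
\label{T:semisimple}
Let $U$ be a curve over $\F_q$, let $\ell$ be any prime,
and let $\rho\colon \pi_1(U) \to \GL_n(\Q_\ell)$ be continuous and semisimple.
Let $\Pi=\rho(\pi_1(U_{\Fbar_q}))$.
For each $\eps>0$ there exists $c>0$ such that
$\gamma(X_H) \ge c\, (\Pi:H)^{1-\eps}$ for all open $H \le \Pi$.
\end{theorem}

\begin{remark}
We do not remove the $\eps$, and our constants depend on $p$.
Also, Theorem~\ref{T:modular} says nothing about large \emph{prime} levels
for a family with infinite local monodromy.
\end{remark}

\section{Functions of small degree}
\label{S:small}

Theorems \ref{T:etale} and~\ref{T:chief} will be proved by contradiction.
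Through Section~\ref{S:chief} we fix $q$, a number $0<\eps<1$,
and a sequence of geometric Galois covers $X \to Y$ over $\F_q$,
each unramified above a chosen point of $Y(\F_q)$, such that
\[
  D:=|G| \to \infty \qquad\text{and}\qquad d:=\gamma(X) \le D^{1-\eps}.
\]
Asymptotic notation refers to this sequence,
and we discard finitely many of its terms whenever convenient.

We work over $k=\Fbar_q$.
Let $\phi\colon X \to X$ be the $q$-power Frobenius $k$-morphism;
it commutes with $G$.
Let $O \subseteq X(k)$ be the fiber above the chosen point.
It is a free $G$-orbit, and $\phi$ permutes it.
Let $\sigma$ be the automorphism of $k(X)$ that is trivial on $\F_q(X)$
and is the $q$-th power map on $k$, so that
\[
  (\sigma f)(\phi x)=f(x)^q .
\]
The group $\Gamma:=G \times \langle \sigma \rangle$ acts on $k(X)$,
with $gf=f \circ g^{-1}$,
and compatibly on $X(k)$, with $\sigma x=\phi x$.

Let $\calF$ be the $\Gamma$-orbit of a function of degree $d$.
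It is a finite set of functions of degree $d$.
A \defi{box of length $t$} is a product of $t$ vector spaces
of the form $k+kf$ with $f \in \calF$.
The polar divisors of its elements are bounded by a single divisor
of degree $td$, whose points we call the poles of the box.
Hence the box has dimension at most $td+1$,
and its nonzero elements have at most $td$ zeros, counted with multiplicity.

\begin{lemma}
\label{L:box}
There is a box $B=\prod_{i=1}^s (k+kf_i)$, with $1 \le s \le 2\log_2 d+1$,
such that every $f \in \calF$ is a quotient $u_f/v_f$ of elements of $B$.
\end{lemma}

\begin{proof}
Start with a box $B$ of length $1$.
If some $f \in \calF$ is not a quotient of elements of $B$,
then $B \cap fB=0$, and replacing $B$ by $B+fB$ doubles the dimension.
At length $s$ we have $2^s \le sd+1$,
which forces $2^{(s-1)/2} \le d$.
\end{proof}

Fix such $B$, $u_f$, $v_f$, and put $\iota=(f_1,\ldots,f_s)$.
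We also fix expressions for $u_f$ and $v_f$
as polynomials of degree at most $s$ in $f_1,\ldots,f_s$.

\begin{lemma}
\label{L:doubling}
Fix an integer $A \ge 2$.
Suppose that $1 \le h(a) \le D$ for all $a$ of the form $a_0A^l$
in the interval $[a_0,a_0D^{\eps/4}]$.
Then $h(Aa) \le A^{5/\eps} h(a)$ for some such $a$
with $Aa$ also in the interval.
\end{lemma}

\begin{proof}
Otherwise $h$ would grow by a factor $D^{5/4-o(1)}$ along the interval.
\end{proof}

\section{The envelope of an unramified cover}
\label{S:envelope}

In this section and the next, $Y$ is fixed and $X \to Y$ is \'etale.

\subsection{Slopes}

Let $F$ denote absolute Frobenius.
For a vector bundle $E$ on a curve, put
\[
  \mubar(E)=\lim_{e \to \infty} p^{-e} \mu_{\max}(F^{e*}E).
\]
This is at least the slope of $E$.
It does not increase on passing to a subsheaf,
it is at most the maximum of its values on the graded pieces of a filtration
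by subbundles,
and pullback by a finite morphism multiplies it by the degree.
By the Riemann--Roch theorem, $F^{e*}E$ embeds in $L^{\oplus \rk E}$
for a line bundle $L$ of degree $p^e \mubar(E)+O(1)$, as $e \to \infty$.
It follows that
\begin{equation}
\label{E:tensor}
  \mubar(E \otimes E') \le \mubar(E)+\mubar(E')
  \qquad\text{and}\qquad
  \mubar(\Phi(E)) \le j\, \mubar(E)
\end{equation}
for every homogeneous polynomial functor $\Phi$ of degree $j$.
Examples are $\Sym^j E$, $\bigwedge^j E$,
and the degree $j$ part of the quotient of $\Sym E$
by the $p^e$-th powers of sections of $E$.
Call $E$ \defi{numerically flat} if $\mubar(E)=\mubar(E^\vee)=0$.
If $\deg E=0$, either equality implies the other.

\begin{lemma}
\label{L:gap}
If $E$ is a $\Gamma$-equivariant vector bundle of bounded rank on $X$,
and $\mubar(E)$ and $\mubar(E^\vee)$ are at most $o(D)$,
then $E$ is numerically flat.
\end{lemma}

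\begin{proof}
Since $G$ acts freely, $E$ descends to $Y_k$.
The action of $\sigma$ descends it further to a bundle $E_0$ over $\F_q$
\cite[Proposition~1.1]{Drinfeld}.
The numbers $\mubar(E_0)$ and $\mubar(E_0^\vee)$ have nonnegative sum
and are at most $o(1)$, so both tend to $0$.
Bundles on $Y$ of bounded rank with bounded Harder--Narasimhan slopes
form a bounded family, so only finitely many are defined over $\F_q$.
Thus both numbers are eventually $0$.
\end{proof}

\subsection{Producing new equations}

Let $(R,\mm)$ be the local ring at a point, not necessarily closed,
of a smooth $k$-scheme.
For an ideal $J \subseteq \mm$, let $c(J)$ be the dimension
of its image in $\mm/\mm^2$.
Since $k$ is perfect, $c(J)$ is also the dimension of the span of $dJ$
in $\Omega_{R/k} \otimes R/\mm$.

For an ideal $I$ and a power $Q$ of $p$,
let $I^{[Q]}$ be generated by the $Q$-th powers of the elements of $I$,
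and let $I^{[1/Q]}$ be the smallest ideal $I'$ with $I \subseteq I'^{[Q]}$.
It is generated by the $Q$-th roots of the coordinates of generators of $I$
in a basis of $R$ over $R^Q$ \cite[\S2]{BMS}.
Let $\Jac_r(I)$ be generated by the coefficients of the forms
$da_1 \wedge \cdots \wedge da_r$ with $a_i \in I$.
Modulo $I$, it is enough to take the $a_i$ among given generators.

\begin{lemma}
\label{L:local}
Let $J \subseteq \mm$ and $c=c(J)$.
If $R/J$ is not regular,
then an ideal $J' \subseteq \mm$ with $c(J')>c$ can be obtained from $J$
by at most $1+p(\dim R-c)$ operations of the types
\[
  \textup{(A)} \quad I \mapsto I+\bigl(I^{c(Q-1)+1}\bigr)^{[1/Q]},
  \qquad\qquad
  \textup{(B)} \quad I \mapsto I+\Jac_{c+1}(I).
\]
\end{lemma}

\begin{proof}
Choose a regular system of parameters $(y,z)$ of $R$
with $y=(y_1,\ldots,y_c)$ in $J$.
By hypothesis $J \ne (y)$,
so there is a largest $Q=p^e \ge 1$ with $J \subseteq (y)+\mm^{[Q]}$.
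Then $J^{c(Q-1)+1} \subseteq \mm^{[Q]}$,
so operation (A) gives an ideal $J_1 \subseteq \mm$.

Suppose that $J_1 \subseteq (y)+\mm^{[p]}$.
Then $(y_1 \cdots y_c)^{Q-1} J$ lies in the ideal generated by
the $y_i^Q$ and the $z_j^{pQ}$.
Expanding in power series, we get $J \subseteq (y)+\mm^{[pQ]}$,
contrary to the choice of $Q$.
So there exists $a \in J_1$ outside $(y)+\mm^{[p]}$.

Complete $(y,z)$ to a system of \'etale coordinates
by lifting a separating transcendence basis of $R/\mm$.
This determines a coefficient field of the completion of $R$,
killed by the $\partial/\partial z_j$.
The expansion of $a$ contains a monomial $z^\alpha$ with all $\alpha_j<p$,
so $\partial_z^\alpha a$ is a unit.
If $J_1 \subseteq I \subseteq \mm$ and $c(I)=c$,
then $I+\Jac_{c+1}(I)$ lies in $\mm$,
and it contains $\partial b/\partial z_j$ for all $b \in I$,
as one sees from $dy_1 \wedge \cdots \wedge dy_c \wedge db$.
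Hence, when (B) is applied repeatedly to $J_1$,
we must reach an ideal in $\mm$ with $c(I)>c$ in fewer than $|\alpha|$ steps.
\end{proof}

\subsection{Construction of an envelope}

An \defi{envelope} of $X$ is a smooth irreducible $k$-scheme $V$ of finite type,
not necessarily separated,
together with an action of $\Gamma$ compatible with its action on $k$
and an equivariant morphism $i\colon X \to V$, such that:
\begin{enumerate}
\item[(E1)] $i^*\Omega_V$ is numerically flat.
\item[(E2)] There is a line bundle $L$ on $V$ with $\deg i^*L \le 2sd$,
having sections $\alpha,\beta$ with $i^*\beta \ne 0$ and $i^*\alpha/i^*\beta=f_1$.
\end{enumerate}

\begin{proposition}
\label{P:envelope}
The curve $X$ has an envelope of dimension less than $m:=\lceil 8/\eps \rceil$.
\end{proposition}

\begin{proof}
\emph{Step 1: the local ring at the generic point.}
Let $\pp \subseteq k[T_1,\ldots,T_s]$ be the ideal of relations
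among $f_1,\ldots,f_s$, and let $R$ be the localization at $\pp$.
Let $J_t \subseteq R$ be generated by the elements of $\pp$
of degree at most $t$, and put $c(t)=c(J_t)$.

Let $t_0=D^{\eps/4}$.
In any $m$ of the variables there are at least $(t_0/m)^m \ge D^2/m^m$ monomials
with all exponents at most $t_0/m$.
Their values lie in a box of length at most $t_0$,
so they are linearly dependent.
A nonzero relation of least degree in these variables is not a $p$-th power,
so one of its partial derivatives is outside $\pp$.
Thus any $m$ of the $dT_j$ are dependent modulo $dJ_{t_0}$
over the residue field,
and $s-m<c(t)<s$ for all $t \ge t_0$.

Put $\lambda=(s+1)^{pm+3}=D^{o(1)}$.
Since $c(t)$ is nondecreasing,
there exists $t=t_0\lambda^{2l}$ with $0 \le l \le m$
such that $c(t)=c(\lambda^2 t)=:c$.
Each operation of Lemma~\ref{L:local} multiplies a bound for the degrees
of polynomial generators by at most $c+1$
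(for (A), use a basis of monomials).
So that lemma shows that $R/J_t$ and $R/J_{\lambda t}$ are regular.
They have the same dimension, so $J_t=J_{\lambda t}$.
Let $\OO=R/J_t$, and let $K$ be its fraction field. Then
\begin{equation}
\label{E:relations}
  \text{every element of $\pp$ of degree at most $\lambda t$ vanishes in $\OO$.}
\end{equation}

\emph{Step 2: the action of $\Gamma$.}
For $f \in \calF$ put $\tilde f=u_f(T)/v_f(T) \in \OO$.
By \eqref{E:relations}, $\tilde f_j=T_j$.
Given $\tau \in \Gamma$, map $k[T]$ to $\OO$
by applying $\tau$ to $k$ and sending $T_j$ to $\widetilde{\tau f_j}$.
This lifts the action of $\tau$ on the residue field $k(\calF)$,
so it extends to $R$.
A relation of degree at most $t$ is sent to a fraction
whose numerator is a relation of degree at most $s^2t$.
By \eqref{E:relations} we obtain an endomorphism $\tau$ of $\OO$.
The elements $\tau \tilde f$ and $\widetilde{\tau f}$
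are quotients of polynomials of degree at most $s^3$ with the same residue,
so they are equal.
Hence $\Gamma$ acts on $\OO$ and on $K$.

\emph{Step 3: the scheme $V$.}
Let $n=s-c<m$.
Choose generators $y_1,\ldots,y_c \in \pp$ of $J_t$ of degree at most $t$.
Number the variables so that
$\Delta:=\det(\partial y_j/\partial T_{n+l})_{1 \le j,l \le c}$ is not in $\pp$.
Let $\Spec A$ be the connected component containing $\pp$
of the smooth affine scheme $\{y=0,\ \Delta \ne 0\}$.
It has function field $K$ and \'etale coordinates $T_1,\ldots,T_n$.
For $x \in X(k)$ such that $\iota$ is regular at $x$ and $\Delta(\iota x) \ne 0$,
let $A_x \subseteq K$ be the local ring of $A$ at $\iota x$.

A polynomial of degree $e$ in $f_1,\ldots,f_s$ lies in a box of length $se$,
and $s^{O(1)}td \le D^{1-3\eps/4+o(1)}$.
Put $M=D^{1-\eps/2}$.
We claim that for each $\tau \in \Gamma$,
\begin{equation}
\label{E:most}
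  \text{$A_x$ and $A_{\tau x}$ are defined and $\tau A_x=A_{\tau x}$,
  for all but at most $M$ points $x$.}
\end{equation}
Indeed, if both rings are defined and the $v_{\tau f_j}$ do not vanish
at $\tau x$, then $\tau A_x \subseteq A_{\tau x}$.
The same argument for $\tau^{-1}$ gives the opposite inclusion.

Fix any $x \in X(k)$.
Its $G$-orbit has $D$ points.
If $g,g' \in G$ are independent and uniformly distributed,
then so are $g$ and $g'g^{-1}$,
and \eqref{E:most} shows that $g^{-1}A_{gx}=g'^{-1}A_{g'x}$
with probability at least $1-M/D$.
So there is a unique ring $\OO_x \subseteq K$
that equals $g^{-1}A_{gx}$ for all but at most $M$ elements $g$.
Call such $g$ \defi{good for $x$}.
We have $\tau \OO_x=\OO_{\tau x}$ for all $\tau \in \Gamma$:
this is clear for $\tau \in G$,
and for $\tau=\sigma$ it follows from \eqref{E:most}.

The ring $A$ has finitely many $\Gamma$-translates in $K$,
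since a power of $\sigma$ fixes a finite set of $k$-algebra generators.
Glue their spectra by identifying points that have the same local ring;
for any two of them, such points form an open subset of each.
This gives a smooth irreducible $V$ with an action of $\Gamma$.
Each $\OO_x$ is a point of $V$.
For all but finitely many $x$, every $g$ is good for $x$.
So if $g$ is good for $x$, the map $x' \mapsto \OO_{x'}$
is given near $x$ by the morphism $\iota \circ g$ to the chart $\Spec g^{-1}A$.
These morphisms glue to an equivariant morphism $i\colon X \to V$.

\emph{Step 4: degrees.}
We use the following averaging principle.
Suppose that for each $g \in G$ we have an effective divisor $Z_g$ on $X$
of degree at most $N$, and that $Z$ is an effective divisor
with $Z \le Z_g$ at $x$ whenever $g$ is good for $x$.
Then $\deg Z \le 2N$, because at least half of the $g$ are good for each $x$.

Let $L$ be the line bundle of the polar divisor of $\tilde f_1$ on $V$,
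with the two sections given by $\tilde f_1$ and $1$.
If $g$ is good for $x$, a local equation of this divisor
divides $g^{-1}v_{gf_1}(T)$ in $\OO_x$.
The function $g^{-1}v_{gf_1}$ has at most $sd$ zeros on $X$.
This proves (E2).

Let $E=i^*\Omega_V$.
If $g$ is good for $x$,
then $d(g^{-1}T_1),\ldots,d(g^{-1}T_n)$ is a basis of $E$ at $x$.
By Cramer's rule, the matrix expressing this basis in terms of
$dT_1,\ldots,dT_n$ has a common denominator
$\Delta \prod_j v_{g^{-1}f_j}^2$,
and the denominator and numerators have degree $s^{O(1)}t$.
So on $X$ its entries have poles bounded by one divisor of degree at most $M$.
The same holds for its inverse,
which is a translate of the matrix attached to $g^{-1}$.
By averaging, the rational sections $dT_1,\ldots,dT_n$ of $E$
have poles bounded by one divisor of degree at most $2M$,
and so do the dual sections of $E^\vee$.
Thus $E^\vee$ and $E$ embed in direct sums of line bundles
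of degree at most $2M$.
Lemma~\ref{L:gap} gives (E1).
\end{proof}

\subsection{Minimal envelopes}

From now on, $V$ is an envelope of least dimension $n$, and $E=i^*\Omega_V$.

\begin{proposition}
\label{P:injective}
If $\calE$ is a vector bundle on $V$ with $\mubar(i^*\calE) \le D^{1-\eps/4}$,
then the map $H^0(V,\calE) \to H^0(X,i^*\calE)$ is injective.
\end{proposition}

\begin{proof}
For $\mu>0$, call an ideal sheaf on $V$ \defi{$\mu$-small}
if it is the zero ideal of a section $w$ of a vector bundle $\calE$
with $\mubar(i^*\calE) \le \mu$.
Direct sums show that a sum of $\mu$-small ideals is $\mu$-small.
Let $I$ be $\mu$-small, defined by $(\calE,w)$.
We make three observations, using (E1) and \eqref{E:tensor}.

First, $I^a$ is $a\mu$-small, being the zero ideal of $w^{\otimes a}$.

Second, for $Q=p^e$ the ideal $I^{[1/Q]}$ is $(\mu/Q)$-small.
It is the zero ideal of $w$ viewed as a section of $F^e_*\calE$.
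The powers of the ideal of the diagonal filter $F^{e*}F^e_*\calE$,
and the associated graded bundle is $\calE$ tensored with
the quotient of $\Sym \Omega_V$ by the $Q$-th powers.
So $Q\, \mubar(i^*F^e_*\calE) \le \mu$.

Third, $I+\Jac_r(I)$ is $r\mu$-small.
Let $\calP$ be the bundle of $1$-jets of $\calE$,
an extension of $\calE$ by $\Omega_V \otimes \calE$.
Let $\calP'$ be the quotient of $\calP^{\otimes r}$ by the kernel of
$(\Omega_V \otimes \calE)^{\otimes r} \to
\bigwedge^r \Omega_V \otimes \calE^{\otimes r}$.
It is an iterated extension of the latter bundle
and bundles $\Omega_V^{\otimes j} \otimes \calE^{\otimes r}$,
so $\mubar(i^*\calP') \le r\mu$.
Modulo $I$, the jet of $w$ equals $dw \in \Omega_V \otimes \calE$.
Hence $w$ and the image in $\calP'$ of the $r$-th tensor power of its jet
together have zero ideal $I+\Jac_r(I)$.

Consequently each operation of Lemma~\ref{L:local}
turns a $\mu$-small ideal into a $(c+1)\mu$-small one.
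Since $V$ is noetherian, there is a largest $\mu$-small ideal $I_\mu$
that vanishes on $i(X)$.
It is $\Gamma$-stable, and it increases with $\mu$.
Let $R$ now be the local ring of $V$ at the generic point of $i(X)$;
it has dimension $n-1$.
Put $\lambda=n^{1+pn}$.
By the pigeonhole principle,
there exists $\mu=\lambda^l D^{1-\eps/4}$ with $0 \le l \le n$
such that $c(I_\mu R)=c(I_{\lambda\mu}R)=:c$.
By Lemma~\ref{L:local}, $R/I_\mu R$ is regular.
If $c=0$, then $I_\mu=0$, and we are done.

Suppose that $c>0$, and let $I_\mu$ be defined by $(\calE,w)$.
The differentials of the sections of $I_\mu$ generate
a $\Gamma$-stable subsheaf $N \subseteq E$ of rank $c$,
which is a quotient of $i^*\calE^\vee$.
So $\mubar(N) \le 0$ and $\mubar(N^\vee) \le \mu=o(D)$.
By Lemma~\ref{L:gap}, $\deg N=0$.
Since $E$ is numerically flat,
$N$ is a subbundle and $E/N$ is numerically flat.

Thus at each point $i(x)$ the ideal $I_\mu$ contains $c$ elements
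with independent differentials.
They define a smooth, hence integral, germ.
All of $I_\mu$ vanishes on this germ,
since it does so after localizing to $R$.
So the subscheme defined by $I_\mu$ is smooth along $i(X)$,
and its cotangent bundle pulls back to $E/N$.
The component of its smooth locus that contains $i(X)$
is an envelope of dimension $n-c$, a contradiction.
\end{proof}

\section{Unramified covers}
\label{S:etale}

\begin{proof}[Proof of Theorem~\ref{T:etale}]
After enlarging $\F_q$ we may assume that $Y(\F_q) \ne \emptyset$.
If the theorem fails, we have a sequence as in Section~\ref{S:small},
and minimal envelopes $V$.
The formula $\phi^*z=(\sigma^{-1}z)^q$ defines a $k$-morphism
$\phi\colon V \to V$ with zero differential, commuting with $G$ and with $i$.

For a subspace $S \subseteq H^0(V,\calE)$,
let $\rk S$ be the rank of the subsheaf of $i^*\calE$ that it generates.
For $0 \le a \le D^{1-\eps/4}$, define
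\[
  h(a)=\sup \left\{ \frac{\dim S}{\rk S} :
  0 \ne S \subseteq H^0(V,\calE),\ \mubar(i^*\calE) \le a \right\}.
\]
No nonzero section of such an $i^*\calE$ vanishes to order greater than $a$
at a point.
So Proposition~\ref{P:injective} gives $1 \le h(a) \le a+1$.
By Lemma~\ref{L:doubling}, there exists $a \ge D^{1-\eps/2}$ with
$(q+2)a \le D^{1-\eps/4}$ and
\begin{equation}
\label{E:doubling}
  h(2a) \le h((q+2)a) \le \kappa\, h(a), \qquad \kappa:=(q+2)^{5/\eps}.
\end{equation}
Fix an integer $r>8\kappa^2$.
Choose $0 \ne W \subseteq H^0(V,\calM)$
with $\mubar(i^*\calM) \le a$ and $\dim W \ge \frac12 h(a) \rk W$.

\emph{The diagonal.}
Filter $W \otimes W \subseteq H^0(V \times V,\calM \boxtimes \calM)$
by the order of vanishing along the diagonal, which is locally closed.
The graded pieces are subspaces
\[
  S_j \subseteq H^0(V,\Sym^j \Omega_V \otimes \calM \otimes \calM).
\]
By (E1), these bundles have $\mubar \le 2a$ on $X$, however large $j$ is.
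Hence
\begin{equation}
\label{E:ranks}
  \sum_j \rk S_j \ge \frac{(\dim W)^2}{h(2a)}.
\end{equation}

For $x \in X(k)$, let $S_j(x)$ be the space of values of $S_j$ at $i(x)$.
Let $\calG_j$ be the saturation of the sheaf on $X$ generated by $S_j$.
The wedge product of $\rk S_j$ generically independent elements of $S_j$
is a nonzero section of $\det \calG_j$
that vanishes at $x$ to order at least $\rk S_j-\dim S_j(x)$.
So
\[
  \sum_{x \in O} \bigl(\rk S_j-\dim S_j(x)\bigr)
  \le \deg \calG_j \le 2a \rk S_j .
\]
Since $a=o(D)$ and $\phi$ permutes $O$,
all but $o(D)$ points $x \in O$ satisfy
\begin{equation}
\label{E:typical}
  \sum_{l=0}^{r-1} \sum_j \dim S_j(x_l) \ge \frac r2 \sum_j \rk S_j,
  \qquad\text{where } x_l=\phi^l x.
\end{equation}
The functions $f_1 \circ \phi^l$ for $l<r$ have distinct degrees,
all at most $q^rd$,
so any two of them agree at no more than $2q^rd=o(D)$ points.
We may therefore choose $x$ so that \eqref{E:typical} holds,
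the values $f_1(x_l)$ are distinct,
and $\beta$ does not vanish at any of the points $v_l:=i(x_l)$.
Then the section
\[
  u_l=\prod_{l' \ne l} \bigl(\alpha-f_1(x_{l'})\beta\bigr)
\]
of $L^{r-1}$ is nonzero at $v_l$ and vanishes at the other $v_{l'}$.

\emph{The graph of Frobenius.}
Choose $g \in G$ with $g\phi x=x$, and let $\psi=g\phi$.
Since $g$ commutes with $\phi$, the map $\psi$ fixes every $v_l$.
Let
\[
  S \subseteq H^0(V,\calM \otimes \psi^*\calM \otimes L^{r-1})
\]
be spanned by the sections $u_l \cdot (1,\psi)^*P$ with $P \in W \otimes W$.
We have $\rk S \le (\rk W)^2$,
and this bundle has $\mubar \le a+qa+2rsd \le (q+2)a$ on $X$.
So
\begin{equation}
\label{E:upper}
  \dim S \le h((q+2)a)\, (\rk W)^2 .
\end{equation}

If $z$ is a local parameter at $v_l$,
then $(1,\psi)^*(z \otimes 1-1 \otimes z)=z-\psi^*z$ agrees with $z$
to first order.
Hence, if $P$ vanishes to order $j$ along the diagonal,
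with leading term $w \in S_j$,
then $(1,\psi)^*P$ vanishes to order at least $j$ at $v_l$,
and its term of degree $j$ is $w(v_l)$.
Filter $S$ by the minimum of the orders of vanishing at $v_0,\ldots,v_{r-1}$.
Because of the factors $u_l$,
the $j$-th graded piece contains a copy of $\bigoplus_l S_j(x_l)$.
Now \eqref{E:typical} and \eqref{E:ranks} give
\[
  \dim S \ge \frac r2 \cdot \frac{(\dim W)^2}{h(2a)}
  \ge \frac r8 \cdot \frac{h(a)^2}{h(2a)}\, (\rk W)^2 .
\]
Comparing with \eqref{E:upper} and using \eqref{E:doubling},
we get $r \le 8\kappa^2$, a contradiction.
\end{proof}

\section{Covers with small chief factors}
\label{S:chief}

We return to the setting of Section~\ref{S:small}, and put $\delta=d/D$.
Thus $\delta (\log D)^{O(1)}=o(1)$.
Random elements of finite sets are uniformly distributed,
and functions take values in $\PP^1(k)$.

\subsection{Points that are hard to separate}

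For $x,y \in O$, let
\[
  \rho(x,y)=\max_{f \in \calF}\ \Pr_{g \in G}\bigl[f(gx) \ne f(gy)\bigr].
\]
This is a pseudometric, invariant under $G$ and $\phi$.
Write $x \sim y$ if $\rho(x,y) \le 4s\delta$.

\begin{lemma}
\label{L:equivalence}
The relation $\sim$ is an equivalence relation,
and its classes have at most $2d$ elements.
If $x \not\sim y$, then $\iota(ax) \ne \iota(ay)$
for at least half of the $a \in G$.
\end{lemma}

\begin{proof}
Let $\rho=\rho(x,y)$, attained by $f$,
and let $\eta=\Pr_a[\iota(ax)=\iota(ay)]$.
For independent $a,g \in G$, the event that
$\iota(ax)=\iota(ay)$ and $f(gx) \ne f(gy)$ has probability $\eta\rho$.
Write $f \circ ga^{-1}=u/v$ as in Lemma~\ref{L:box}.
When the event occurs, $ax$ is a pole of $B$ or a zero of $v$.
Since $ga^{-1}$ is independent of $a$, we get $\eta\rho \le 2s\delta$.

Also $\eta \ge 1-s\rho$.
So $\rho \le 1/(2s)$ implies $\rho \le 4s\delta$.
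Since $8s\delta \le 1/(2s)$, the triangle inequality gives transitivity.
If $x \not\sim y$, then $\rho>1/(2s)$, so $\eta \le 4s^2\delta \le 1/2$.
Finally, each $y \sim x$ satisfies $f_1(gy)=f_1(gx)$ for at least half of the $g$,
while for each $g$ at most $d$ points $y$ do so.
\end{proof}

Let $\Omega=O/{\sim}$.
It is a transitive $G$-set with a commuting action of $\phi$,
and $|\Omega| \to \infty$.

\subsection{Interpolation}

Fix $e \ge 1$.
Put $Q=q^e$, $n=\lceil 3\log_2 D \rceil$, and $\nu=(Q-1)sn^2$.
For $a \in G$, let $B_a=\{w \circ a : w \in B^\nu\}$.
This is a box of length $s\nu=(\log D)^{O(1)}$.

\begin{lemma}
\label{L:interpolation}
Let $g \in G$, and let $Z \subseteq O$ be a set of pairwise inequivalent points
such that $\phi^e x \sim gx$ for all $x \in Z$.
Let $Z(a)$ be a largest subset of $Z$ that contains no pole of $B_a$
and is such that $B_a \to k^{Z(a)}$ is surjective.
Then the mean of $|Z(a)|$ over $a \in G$ is $(1-o(1))|Z|$,
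uniformly in $g$ and $Z$.
\end{lemma}

\begin{proof}
Choose $a,b_1,\ldots,b_n \in G$ independently.
By Lemma~\ref{L:equivalence},
the $sn$ functions $w=f_i \circ b_j$ separate the points of $Z$
with probability at least $1-D^2 2^{-n} \ge 1-1/D$.
For each such $w$ and each $0 \le l<n$, define
\[
  w_l=(\sigma^{el}f_i) \circ b_j g^l \in \calF,
  \qquad\text{and write}\qquad
  w_l \circ a^{-1}=u_{w,l}/v_{w,l}
\]
as in Lemma~\ref{L:box}.
Let $Z'$ be the set of $x \in Z$ such that $ax$ is not a pole of $B$ and
\[
  w(x)^{Q^l}=w_l(x), \qquad v_{w,l}(ax) \ne 0 \qquad\text{for all $w$ and $l$.}
\]
We have $w(x)^{Q^l}=(\sigma^{el}f_i)(b_j \phi^{el}x)$
and $\phi^{el}x \sim g^l x$,
so each condition of the first kind fails with probability at most $4s\delta$.
Each condition of the second kind fails with probability at most $s\delta$,
because $b_jg^la^{-1}$ is independent of $a$.
Hence each $x \in Z$ lies in $Z'$ with probability $1-o(1)$.

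Suppose that the $w$ separate $Z$.
They are finite on $Z'$, so by Lagrange interpolation
every function on $Z'$ is a polynomial of degree less than $D$ in the $w$.
Writing the exponents in base $Q$, we express it as a polynomial
of degree at most $Q-1$ in each $w_l$.
Multiplication by $\prod_{w,l} (v_{w,l} \circ a)^{Q-1}$,
which is nowhere zero on $Z'$, carries all such polynomials into $B_a$.
So $|Z(a)| \ge |Z'|$.
\end{proof}

\subsection{Counting stable orbits}

\begin{proposition}
\label{P:orbits}
Fix $e \ge 1$ and an integer $r>2(q^e+2)^{10/\eps}$.
Let $G' \le G$ have index $D^{o(1)}$, and let $\psi=g_0\phi^e$ with $g_0 \in G$.
Then fewer than $r$ of the $G'$-orbits in $\Omega$ are stable under $\psi$.
\end{proposition}

\begin{proof}
Suppose that $\Omega'$ is a union of $r$ stable orbits.
Let $h(t)$ now be the largest dimension of a box of length $t$.
By Lemma~\ref{L:doubling}, there is an integer $t$
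with $D^{\eps/4} \le t \le D^{\eps/2}$ and
\[
  h(2t) \le h((Q+2)t) \le \kappa\, h(t), \qquad \kappa:=(Q+2)^{5/\eps}.
\]
Note that $std/|G'|=o(1)$.
Let $W$ be a box of length $t$ and dimension $h(t)$,
and view the elements of $W \otimes W$ as functions on $X \times X$.
Put $m=\lceil h(t)^2/h(2t) \rceil$.

Choose independently $g_1,\ldots,g_m,b \in G'$, an element $a \in G$,
and a point $x_\omega$ in each class $\omega \in \Omega'$.
Restriction to the graph of $g_j$ maps $W \otimes W$
into a box of length $2t$.
So for each $j \le m$ there is a nonzero $P_j \in W \otimes W$,
depending only on $g_1,\ldots,g_{j-1}$,
that vanishes on the graphs of these elements.
Let $\theta=b\psi$, and let
\[
  Z_j=\{x_\omega : \omega \in \Omega',\ g_j\omega=\theta\omega\}.
\]
Whatever the other choices, $\theta\omega$ is uniformly distributed
in $G'\omega$ as $b$ varies.
So the event $g_j\omega=\theta\omega$ has probability $1/|G'\omega|$,
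independently of those choices, and $|Z_j|$ has mean $r$.

Remove from $Z_j$ the points $x$ of the following four kinds,
and call the remaining set $Z_j'$.
\begin{enumerate}
\item
$x$ is a pole of $W$, or $P_j(x,\cdot)$ is the zero element of $W$.
There are at most $2td$ such points in $O$.
A given point of a class $\omega \in \Omega'$ lies in $Z_j$ with probability
$1/(|\omega|\,|G'\omega|)$.
This is at most $1/|G'|$,
since the union of the classes in $G'\omega$ contains a $G'$-orbit of $O$.
\item
$x$ is not of the first kind,
and $g_jx$ is a pole of $W$ or a zero of $P_j(x,\cdot)$.
Given that $x \in Z_j$, this has probability at most $2td/|G'|$.
\item
$f(g_jx) \ne f(\theta x)$ for one of the $t$ functions $f$ defining $W$.
Write $b=g_jb'$, so that $b'$ and $g_j$ are independent.
The condition $g_j\omega=\theta\omega$ says that $x \sim b'\psi x$.
Given this, the probability is at most $4std/|G'|$,
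by the definition of $\sim$.
\item
$x \notin Z_j(a)$, in the notation of Lemma~\ref{L:interpolation}.
That lemma applies with $g=(bg_0)^{-1}g_j$.
\end{enumerate}
The mean number of points removed is $o(1)$, uniformly in $j$.
So for some outcome we have $\sum_j |Z_j'| \ge rm/2$.

Consider the functions $x \mapsto u(x) P_j(x,\theta x)$ with $u \in B_a$.
They are regular on all the sets $Z_l'$.
At a point of $Z_l'$ we have $P_j(x,\theta x)=P_j(x,g_lx)$,
which is zero if $l<j$ and nonzero if $l=j$.
So for each $j$ these functions vanish on $Z_1',\ldots,Z_{j-1}'$
and take arbitrary values on $Z_j'$.
Together they span a space of dimension at least $\sum_j |Z_j'|$.

For $f \in \calF$, the function $f \circ \theta$
is the $Q$-th power of an element of $\calF$.
So this space lies in a box of length $t+Qt+s\nu \le (Q+2)t$.
Therefore
\[
  \kappa\, h(t) \ge \frac{rm}{2} \ge \frac{r\, h(t)}{2\kappa},
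\]
contradicting $r>2\kappa^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:chief}]
If the theorem fails for some $\eps$,
then for each $C$ there is a cover with
$1 \le \gamma(X)<|G|^{1-\eps}\Lambda(G)^{-C}$.
Letting $C \to \infty$, we get a sequence as in Section~\ref{S:small}
with $\Lambda(G)=D^{o(1)}$.

Let $r_1$ be an integer allowed by Proposition~\ref{P:orbits} for $e=1$,
and let $r_2 \ge r_1$ be one allowed for all $e \le r_1$.
Take a chief series $G=N_0 \supset N_1 \supset \cdots \supset 1$.
Let $j$ be the least index such that $\overline\Omega:=N_j \backslash \Omega$
has at least $r_2$ elements.
Then $|\overline\Omega| \le r_2\Lambda(G)$.
Since $\phi$ commutes with $G$,
all its orbits on $\overline\Omega$ have the same length $e$.

If $e \ge r_1$, choose $g_0$ so that $\psi=g_0\phi$ fixes a point
of $\overline\Omega$.
It then fixes the whole $\phi$-orbit of that point; select $r_1$ points of it.
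If $e<r_1$, then $\psi=\phi^e$ fixes every point of $\overline\Omega$;
select $r_2$ points.
Let $G'$ be the pointwise stabilizer of the selected points.
Its index is at most $(r_2\Lambda(G))^{r_2}=D^{o(1)}$.
It contains $N_j$, so the fibers of $\Omega$ above the selected points
are $G'$-orbits, and they are stable under $\psi$.
This contradicts Proposition~\ref{P:orbits}.
\end{proof}

\section{Group theory}
\label{S:group}

Two lemmas are needed to pass from Galois covers to abstract modular curves.
The first is a version of the usual comparison of level with index.

\begin{lemma}
\label{L:level}
Let $\Pi=\prod_\ell \Pi_\ell$, where each $\Pi_\ell$ is a closed subgroup
of $\GL_n(\Z_\ell)$ that is topologically generated by its pro-$\ell$ subgroups.
Then every open subgroup $H \le \Pi$ contains an open normal subgroup $N$
of $\Pi$ with
\[
  (\Pi:N) \le (\Pi:H)^{C} \qquad\text{and}\qquad \Lambda(\Pi/N) \le L(H)^{n^2},
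\]
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $D=(\Pi:H)$, and let $T$ be the set of $\ell$ with $\Pi_\ell \not\subseteq H$.
These primes are at most $L(H)$.
Suppose that $\ell \in T$ does not divide $D$.
If $H$ projected onto $\Pi_\ell$,
then $H \cap \Pi_\ell$ would be normal in $\Pi_\ell$ of index prime to $\ell$,
so it would equal $\Pi_\ell$.
Hence the projection is a proper subgroup.
Its index is at least $\ell$,
since a pro-$\ell$ group acts trivially on fewer than $\ell$ points.
The product of the indices of all the projections is at most $D$.
Thus $\prod_{\ell \in T} \ell \le D^2$.

For $\ell \in T$, let $P_\ell$ be the kernel of $\Pi_\ell \to \GL_n(\F_\ell)$,
and let $\ell^a$ be the exact power of $\ell$ dividing $D$.
The pro-$\ell$ group $P_\ell$ is normal in $\Pi$,
so $(P_\ell:P_\ell \cap H)$ divides $\ell^a$.
Hence $H$ contains the closed subgroup $N_\ell$
generated by the $\ell^a$-th powers in $P_\ell$.
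The rank of $P_\ell$ is bounded in terms of $n$,
and a finite $\ell$-group of bounded rank and of exponent dividing $\ell^a$
has order $\ell^{O(a)}$ \cite[Chapters 2 and~5]{DDMS}.
So $(\Pi_\ell:N_\ell) \le \ell^{n^2+O(a)}$.
Take $N=\prod_{\ell \in T} N_\ell \times \prod_{\ell \notin T} \Pi_\ell$.
The bound on $\Lambda$ follows from the congruence filtration.
\end{proof}

A compact subgroup of $\GL_n(\Q_\ell)$ is \defi{almost hyperspecial}
if its Zariski closure $\mathbf G$ is connected and semisimple,
and its inverse image in $\mathbf G^{\mathrm{sc}}(\Q_\ell)$ is hyperspecial,
where $\mathbf G^{\mathrm{sc}}$ is the simply connected cover.

\begin{lemma}
\label{L:inner}
Let $\Pi_\ell \trianglelefteq A$ be closed subgroups of $\GL_n(\Z_\ell)$.
Assume either that
\begin{enumerate}
\item[(i)] $\Pi_\ell$ is trivial modulo $\ell^2$,
and $\Lie \Pi_\ell$ is a direct factor of $\Lie A$; or that
\item[(ii)] $\Pi_\ell$ is almost hyperspecial.
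\end{enumerate}
Then for some $a \ge 1$, the $a$-th power of every element of $A$
acts on $\Pi_\ell$ as an inner automorphism.
In case \textup{(ii)}, $a$ depends only on $n$.
\end{lemma}

\begin{proof}
(i) The complementary factor commutes with $\log \Pi_\ell$.
So the product of $\Pi_\ell$ with its centralizer is an open normal subgroup
of $A$.

(ii) The order of the outer automorphism group of $\mathbf G$,
and the order of the center of $\mathbf G^{\mathrm{sc}}$,
are bounded in terms of $n$.
The latter order kills the cokernel of
$\mathbf G^{\mathrm{sc}}(\Q_\ell) \to \mathbf G^{\mathrm{ad}}(\Q_\ell)$.
So a bounded power of any element of $A$ acts on $\mathbf G$
as conjugation by some $g \in \mathbf G^{\mathrm{sc}}(\Q_\ell)$.
This $g$ normalizes the inverse image of $\Pi_\ell$.
A hyperspecial subgroup of a semisimple group is its own normalizer,
so $g$ maps into $\Pi_\ell$.
\end{proof}

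\section{Image of Galois}
\label{S:Galois}

\begin{proposition}
\label{P:system}
Let $U$ be a curve over $\F_q$, and let
$\rho_\ell\colon \pi_1(U) \to \GL_n(\Z_\ell)$ be continuous homomorphisms,
for $\ell$ in some set of primes.
Let $\Pi_\ell$ and $\Pi$ be the images of $\pi_1(U_{\Fbar_q})$
under $\rho_\ell$ and $\prod \rho_\ell$.
Suppose that:
\begin{enumerate}
\item[(a)] $\Pi=\prod \Pi_\ell$.
\item[(b)] Each $\Pi_\ell$ is topologically generated by its pro-$\ell$ subgroups.
\item[(c)] Some $\varphi \in \pi_1(U)$ lying above a positive power of Frobenius
acts on every $\Pi_\ell$ as an inner automorphism.
\end{enumerate}
Then the conclusions of Theorem~\ref{T:modular} hold for $\Pi$.
\end{proposition}

\begin{proof}
Replacing $\varphi$ by a power and enlarging $\F_q$,
we may assume that $\varphi$ lies above Frobenius
and that $U(\F_q) \ne \emptyset$.
By (a) and (c), we may multiply $\varphi$ by an element of $\pi_1(U_{\Fbar_q})$
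so that it centralizes $\Pi$.

Given $H$, choose $N$ by Lemma~\ref{L:level}.
The surjection $\pi_1(U_{\Fbar_q}) \to \Pi/N$ extends to $\pi_1(U)$
by sending $\varphi$ to $1$.
So $X_N$ has a model that is a geometric Galois cover over $\F_q$,
with group $\Pi/N$, unramified above $U$.
By \eqref{E:facts} and Theorem~\ref{T:chief}, for each $\eps'>0$
there exists $C'$ such that
\[
  \gamma(X_H) \ge \frac{\gamma(X_N)}{(H:N)}
  \ge (\Pi:H)\, (\Pi:N)^{-\eps'} L(H)^{-C'}.
\]
For small $\eps'$ we have $(\Pi:N)^{\eps'} \le (\Pi:H)^\eps$.
If $U$ is projective, use Theorem~\ref{T:etale} instead.
\end{proof}

By \eqref{E:facts}, in proving Theorems \ref{T:modular} and~\ref{T:semisimple}
we may replace $U$ by a fixed connected finite \'etale cover,
and enlarge the field of definition.

\begin{proof}[Proof of Theorem~\ref{T:semisimple}]
The Lie algebra of the image of $\rho$ acts semisimply, so it is reductive.
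Its ideal $\Lie \Pi$ is therefore a direct factor.
Pass to a cover on which $\Pi$ is trivial modulo $\ell^2$
with respect to a stable lattice.
Then apply Lemma~\ref{L:inner}(i) and Proposition~\ref{P:system}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:modular}]
By de Jong's theorem on alterations,
after passing to a cover we may assume that the local monodromy
is unipotent, hence tame, for all $\ell \ne p$.
Spread out the family and specialize it to $\Fbar_p$, as in \cite[\S4.2]{CHT}.
By the specialization theorem for the tame fundamental group,
$\Pi$ is unchanged and each $X_H$ has good reduction
to the corresponding curve for the new family.
So we may assume that $k=\Fbar_q$ and that the family is defined over $\F_q$.
Choose stable lattices in the cohomology.

After passing to a further cover, the following are known.
The Zariski closure of each $\Pi_\ell$ is connected and semisimple,
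and for large $\ell$ the reduction of $\Pi_\ell$ modulo $\ell$
is generated by its elements of order $\ell$;
these results of Deligne, Larsen--Pink and Cadoret--Tamagawa
are collected in \cite[\S3]{CHT}.
For large $\ell$, the group $\Pi_\ell$ is almost hyperspecial
\cite[Theorems 1.1 and~1.2]{CHT}.
Finally, $\Pi=\prod \Pi_\ell$ \cite[Theorem~1.2]{BGP}.
(That theorem concerns a single cohomological degree;
apply it to the product of $\calX$ with a constant abelian variety
of large dimension.)
These statements can be arranged simultaneously,
since once (b) holds for large $\ell$,
a further cover changes only finitely many of the $\Pi_\ell$.

Replace each of the finitely many remaining factors $\Pi_\ell$
by the kernel of its reduction modulo $\ell^2$.
Now (a) and (b) hold.
A semisimple ideal of a Lie algebra is a direct factor,
so Lemma~\ref{L:inner}(i) applies to these factors,
and Lemma~\ref{L:inner}(ii) applies to all the others.
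This gives (c), and Proposition~\ref{P:system} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:image}]
The image of Galois is open in $\Pi$,
and $Z$ dominates $X_H$ for every open subgroup $H$ containing it.
So $\gamma(X_H) \le \gamma(Z)$ by \eqref{E:facts}.
For the first assertion, apply Theorem~\ref{T:modular}
to the inverse image $H$ of the image of Galois in $\Pi_\ell$,
which has $L(H) \le \ell$.
For the second, apply it to the image of Galois itself.
\end{proof}

\end{document}
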